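# Rainbow paths and trees in graphs of given average degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every properly edge-coloured graph of average degree $d$ contains a rainbow path of length $d-O(\sqrt d\,\log^{3/2}d)$. Hence the rainbow Turán number of the $k$-edge path is $(\frac12+o(1))kn$ for $n\gg k\to\infty$. This settles asymptotically a problem of Keevash, Mubayi, Sudakov and Verstraëte. The best previous upper bound was $(\frac97+o(1))kn$. We obtain the same asymptotics for every $k$-edge tree of maximum degree at most $\sqrt k/\log k$.

## 1. Introduction

A subgraph of an edge-coloured graph is *rainbow* if its edges have distinct colours. The *rainbow Turán number* $\mathrm{ex}^*(n,F)$ is the largest number of edges in a properly edge-coloured $n$-vertex graph with no rainbow copy of $F$. We write $P_k$ for the path of length $k$, that is, with $k$ edges. Logarithms are natural.

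### Previous results

The problem of determining $\mathrm{ex}^*(n,P_k)$ goes back to Keevash, Mubayi, Sudakov and Verstraëte [11]. Johnston, Palmer and Sarkar [9] proved an upper bound of about $3kn/2$. For $k\ge3$ the best known general bounds are
$$\frac k2\,n-O_k(1)\ \le\ \mathrm{ex}^*(n,P_k)\ \le\ \frac{9k+5}{7}\,n .$$
The lower bound is due to Johnston and Rombach [10], and the upper bound to Ergemlidze, Győri and Methuku [5]. The lower bound is conjectured to be tight, and this is known for $k=3,4,5$ (see [8, 9]).

In terms of the average degree $d$, the upper bound gives a rainbow path of length about $7d/18$. Minimum degree $\delta$ gives length about $2\delta/3$ [9].

More is known for regular graphs.

- In $K_n$, Alon, Pokrovskiy and Sudakov [1] found rainbow paths of length $n-o(n)$, and Balogh and Molla [2] obtained $n-O(\sqrt n\log n)$. Bowtell, Montgomery, Müyesser and Pokrovskiy [3] obtained $n-2$ for large $n$, as conjectured by Andersen.
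- In $d$-regular graphs, Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [4] obtained $d-o(d)$, towards Schrijver's conjectured value $d-1$. Wilson [16] extended this to $d$-regular digraphs.

For a general $k$-edge tree $T$, greedy embedding gives $\mathrm{ex}^*(n,T)\le 2kn$. Montgomery, Pokrovskiy and Sudakov [12] showed that a properly coloured complete graph on $(1+o(1))k$ vertices contains a rainbow $T$.

### New results

**Theorem 1.** *Every properly edge-coloured graph of average degree $d\ge2$ contains a rainbow path of length at least $d-23\sqrt d\,(\log d)^{3/2}$. Consequently, for all $n$ and all $k\ge2$,*
$$\mathrm{ex}^*(n,P_k)\le\Big(\frac k2+O\big(\sqrt k\,\log^{3/2}k\big)\Big)n,$$
*with an absolute implied constant.*

This proves the conjecture up to a lower-order term in $k$. We do not prove its exact form, which contains the conjectures of Andersen and Schrijver.

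**Theorem 2.** *For every $\varepsilon>0$ there is $k_0$ such that the following holds for $k\ge k_0$. Every properly edge-coloured graph of average degree at least $(1+\varepsilon)k$ contains a rainbow copy of every tree with $k$ edges and maximum degree at most $\sqrt k/\log k$.*

Disjoint copies of $K_k$ show that this average degree is asymptotically best possible.

Theorem 1 follows from a directed version. Our digraphs have no loops or parallel arcs, but may have opposite arcs. A digraph is *Eulerian* if every vertex $v$ has equal in-degree and out-degree, denoted $d(v)$. An arc-colouring is *proper* if arcs with a common head, or with a common tail, have distinct colours.

**Theorem 3.** *A properly coloured Eulerian digraph with average out-degree $d\ge2$ and minimum out-degree $\delta\ge1$ contains a rainbow directed path of length at least*
$$d\left(1-\frac{16(\log d)^{3/2}}{\sqrt\delta}\right).$$

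For regular graphs and digraphs, this improves the error $o(d)$ of [4, 16] to $O(\sqrt d\log^{3/2}d)$.

The proof also applies to *linear* triple systems, in which two triples share at most one vertex. A *loose path* is a sequence of triples in which consecutive triples share exactly one vertex and all other pairs are disjoint.

**Theorem 4.** *An $n$-vertex linear triple system with no loose path of $k\ge 2$ triples has at most $\big(\frac k3+O(\sqrt k\log^{3/2}k)\big)n$ triples.*

This improves the bound $3kn/2$ of Gyárfás, Ruszinkó and Sárközy [6]. The constant $1/3$ is optimal: take disjoint Steiner triple systems of order between $2k-3$ and $2k$.

### The method and its sources

Part of our argument resembles an idea of Győri, Salia and Zamora [7] for Berge paths. After passing to large minimum degree, they must control an obstruction at the endpoint of a longest path, namely the hyperedges already used. They move the endpoint to the vertices one exchange away and note that the obstruction persists. Since a hyperedge can obstruct only a few endpoints, double counting shows that the obstruction has square-root size.

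Our argument has a similar step, in an averaged form. Our obstruction is the correlation between the availability of a neighbour $u$ of the endpoint and that of the colour $c$ leading to it. It nearly persists when the endpoint moves to a neighbour, while each pair $(c,u)$ belongs to only one endpoint.

The averaging framework is inspired by the proof of the Erdős–Sós conjecture found by GPT-6 Astra (see [14, 15], and [13] for digraphs). From it we take the idea of embedding into a growing random set while moving the root along edges, and the exchange argument in Lemma 7.

## 2. Random subsets

Let $\Omega$ be a finite set and $0<x<1$. Put $y=1-x$ and $\mu=\min(x,y)$. Let $\omega\subseteq\Omega$ contain each element independently with probability $x$. Let $X_i$ be the indicator of $i\in\omega$, and set
$$\alpha_i=\frac{X_i}{x}-1,\qquad \beta_i=\frac{1-X_i}{y}-1 .$$
These variables have mean zero. Their absolute values and their variances are at most $1/\mu$.

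For an increasing function $f:2^\Omega\to\mathbb R$, put
$$\partial_if(\omega)=f(\omega\cup\{i\})-f(\omega\setminus\{i\})\ge0 .$$
The chain rule gives the Margulis–Russo formula
$$I(f):=\sum_{i\in\Omega}\mathbb E\,\partial_if=\frac{d}{dx}\mathbb Ef. \tag{1}$$
If $Z$ does not depend on $X_i$, then averaging over $X_i$ gives
$$\mathbb E[f\alpha_iZ]=y\,\mathbb E[(\partial_if)Z],\qquad \mathbb E[f\beta_iZ]=-x\,\mathbb E[(\partial_if)Z]. \tag{2}$$

For distinct $c,u\in\Omega$ we have $\mathbb Ef(\omega\cup\{c,u\})=\mathbb E[f\,(1+\alpha_c)(1+\alpha_u)]$. The same identity holds for deletion, with $\beta$ in place of $\alpha$. Therefore
$$\begin{aligned}
\mathbb E[f(\omega\cup\{c,u\})-f(\omega)]&=y\,\mathbb E[\partial_cf+\partial_uf]+\mathbb E[f\alpha_c\alpha_u],\\
\mathbb E[f(\omega)-f(\omega\setminus\{c,u\})]&=x\,\mathbb E[\partial_cf+\partial_uf]-\mathbb E[f\beta_c\beta_u].
\end{aligned} \tag{3}$$

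We use Bernstein's inequality in the following form. Let $Z$ be a sum of independent mean-zero variables, each of absolute value at most $M$, with total variance at most $s^2$. Then for $\lambda>0$,
$$\mathbb P\big(|Z|>s\sqrt{2\lambda}+\tfrac23M\lambda\big)\le2e^{-\lambda}. \tag{4}$$

The next lemma controls the quadratic terms in (3) when their coefficients are well spread.

**Lemma 5.** *Let $f:2^\Omega\to[0,L]$ be increasing. Let $0\le m_{cu}\le M$ for $c,u\in\Omega$, with $m_{cc}=0$ and $\sum_um_{cu}\le\rho$ for every $c$. For $\lambda>0$ put*
$$\xi=\sqrt{\frac{2\lambda M\rho}{\mu}}+\frac{2\lambda M}{3\mu},\qquad H=\xi\, I(f)+\frac{2Le^{-\lambda}}{\mu}\sum_{c,u}m_{cu}.$$
*Then*
$$\mathbb E\Big[f\sum_{c,u} m_{cu}\alpha_c\alpha_u\Big]\le yH,\qquad -\mathbb E\Big[f\sum_{c,u} m_{cu}\beta_c\beta_u\Big]\le xH .$$

*Proof.* Let $Z_c=\sum_um_{cu}\alpha_u$, which does not depend on $X_c$. By (2), the first expectation equals $y\sum_c\mathbb E[(\partial_cf)Z_c]$.

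The summands of $Z_c$ are bounded by $M/\mu$ and have total variance at most $M\rho/\mu$. So $\mathbb P(|Z_c|>\xi)\le2e^{-\lambda}$ by (4). We always have $|Z_c|\le\mu^{-1}\sum_um_{cu}$ and $0\le\partial_cf\le L$. Hence
$$\mathbb E[(\partial_cf)Z_c]\le\xi\,\mathbb E\partial_cf+\frac{2Le^{-\lambda}}{\mu}\sum_um_{cu}.$$
Sum over $c$. The second inequality is proved in the same way, using $\beta$. ∎

## 3. Paths

We prove Theorem 3 in a slightly more general setting. Let $D$ be an Eulerian digraph on $n$ vertices, and let $\Omega\supseteq V(D)$ be finite. Suppose that each arc $v\to u$ has a *label* $c\in\Omega\setminus\{u,v\}$.

Let $\mathrm{Out}(v)$ be the set of pairs $(c,u)$ such that $v\to u$ is an arc with label $c$. Define $\mathrm{In}(v)$ in the same way using arcs $u\to v$. We assume:

> **(P)** For each $v$, the $2d(v)$ entries of the pairs in $\mathrm{Out}(v)$ are distinct, and so are those in $\mathrm{In}(v)$.

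Call a directed path *rainbow* if its vertices and labels are all distinct. A proper colouring is the special case in which no label is a vertex.

### Proof of Theorem 3 under assumption (P)

Let $L$ be the maximum length of a rainbow directed path. Put
$$\lambda=3\log d,\qquad \eta=\sqrt{\lambda/\delta}.$$
We may assume that $L\le d$ and that the claimed bound is positive. Since $\delta\le d$, the latter assumption forces $\log d\ge2$ and $d^{-1/2}\le\eta<1/18$.

Fix $x\in[9\eta,1-9\eta]$ and put $\zeta=\eta/\mu$. Then $\zeta\le1/9$ and $\mu^{-2}\le d$.

**Step 1: neighbouring endpoints.** Let $\ell_v(\omega)$ be the maximum length of a rainbow directed path starting at $v$ whose labels and other vertices all lie in $\omega$. This is an increasing function with values in $[0,L]$.

For an arc $e=(v\to u)$ with label $c$,
$$\ell_v(\omega\cup\{c,u\})\ge1+\ell_u(\omega\setminus\{c,v\}),$$
because $e$ can be prepended to any rainbow path from $u$ that avoids $c$ and $v$. Define
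$$g_e=\big[\ell_v(\omega\cup\{c,u\})-\ell_v(\omega)\big]+\big[\ell_u(\omega)-\ell_u(\omega\setminus\{c,v\})\big],\qquad W=\sum_e\mathbb Eg_e .$$
Then $g_e\ge0$ and $g_e\ge1+\ell_u-\ell_v$.

Since $D$ is Eulerian, $\sum_{v\to u}(\ell_u-\ell_v)=0$ for every $\omega$. In particular, the positive terms of this sum make up half of $\sum_{v\to u}|\ell_u-\ell_v|$. It follows that
$$W\ge dn,\qquad \sum_{v\to u}\mathbb E|\ell_u-\ell_v|\le2W. \tag{5}$$

**Step 2: the obstruction.** Put
$$Q_v=\sum_{(c,u)\in\mathrm{Out}(v)}\alpha_c\alpha_u-\sum_{(c,u)\in\mathrm{In}(v)}\beta_c\beta_u .$$
Expand $W$ using (3). By (P), the first-order terms involving $\ell_v$ sum to at most $yI(\ell_v)+xI(\ell_v)=I(\ell_v)$. Thus
$$W\le\sum_vI(\ell_v)+\sum_v\mathbb E[\ell_vQ_v]. \tag{6}$$
We move the endpoint from $v$ to a uniformly chosen out-neighbour $w$. This writes the last sum as $E_1+E_2$, where
$$E_1=\sum_{v\to w}\mathbb E\Big[(\ell_v-\ell_w)\frac{Q_v}{d(v)}\Big],\qquad E_2=\sum_w\mathbb E\Big[\ell_w\sum_{v:\,v\to w}\frac{Q_v}{d(v)}\Big].$$

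**Step 3: moving the endpoint costs little.** By (P), each of the two sums defining $Q_v$ consists of $d(v)$ independent mean-zero terms. Each term has absolute value and variance at most $\mu^{-2}$. By (4), outside an event of probability at most $4d^{-3}$,
$$\frac{|Q_v|}{d(v)}\le2\Big(\sqrt2\,\zeta+\frac23\zeta^2\Big)\le4\zeta .$$
We always have $|Q_v|/d(v)\le2\mu^{-2}\le2d$ and $|\ell_v-\ell_w|\le d$. There are $dn$ arcs, so (5) gives
$$E_1\le8\zeta W+dn\cdot 2d^2\cdot4d^{-3}=8\zeta W+8n. \tag{7}$$

**Step 4: double counting.** Put $\rho_w=\sum_{v:\,v\to w}1/d(v)$, and note that $\sum_w\rho_w=n$. Fix $w$. The $\alpha$-part of $\sum_{v:\,v\to w}Q_v/d(v)$ is $\sum_{c,u}m_{cu}\alpha_c\alpha_u$, where
$$m_{cu}=\sum_{v:\ v\to w,\ (c,u)\in\mathrm{Out}(v)}\frac1{d(v)} .$$
At most one arc with label $c$ enters $u$, so $m_{cu}\le1/\delta$. At most one arc with label $c$ leaves each $v$, so $\sum_um_{cu}\le\rho_w$. Also $\sum_{c,u}m_{cu}=d(w)$. The coefficients of the $\beta$-part have the same three properties, by the same argument with "enters" and "leaves" exchanged.

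Apply Lemma 5 to both parts, with $M=1/\delta$ and $\rho=\rho_w$. Using $\sqrt{2AB}\le A+B/2$, we have
$$\xi=\sqrt{2\eta\rho_w\zeta}+\tfrac23\eta\zeta\le\eta\rho_w+\zeta .$$
Since $x+y=1$, summing over $w$ gives
$$E_2\le\sum_w(\eta\rho_w+\zeta)I(\ell_w)+\frac{2Ld^{-3}}{\mu}\,dn\le\sum_w(\eta\rho_w+\zeta)I(\ell_w)+2n. \tag{8}$$

**Step 5: integration.** By (6), (7) and (8),
$$(1-8\zeta)W\le\sum_w(1+\zeta+\eta\rho_w)I(\ell_w)+10n .$$
Divide by $1+\zeta$, and use $W\ge dn$ and $(1-8\zeta)/(1+\zeta)\ge1-9\zeta$. We obtain
$$\Big(1-\frac{9\eta}{\min(x,1-x)}\Big)dn\le\sum_w(1+\eta\rho_w)I(\ell_w)+10n .$$
Integrate over $x\in[9\eta,1-9\eta]$. By (1), each $I(\ell_w)$ has integral at most $L$. As $\sum_w\rho_w=n$, this gives
$$d\Big(1-18\eta-18\eta\log\frac1{18\eta}\Big)\le(1+\eta)L+10\le L+11\eta d .$$
Finally, $18\log18>29$ and $\log(1/\eta)\le\frac12\log d$. Therefore
$$L\ge d\Big(1-18\eta\log\frac1\eta\Big)\ge d\Big(1-\frac{9\sqrt3\,(\log d)^{3/2}}{\sqrt\delta}\Big).$$
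Since $9\sqrt3<16$, the proof is complete. ∎

### Proof of Theorem 1

Take a subgraph of maximum average degree $d'\ge d$. Its minimum degree is at least $d'/2$. Replace each of its edges by two opposite arcs of the same colour. Since $16\sqrt2<23$, Theorem 3 gives a rainbow path of length at least $d'(1-23\psi(d'))$, where $\psi(t)=(\log t)^{3/2}/\sqrt t$.

We may assume that $23\psi(d)<1$, which forces $d>e^3$. The function $\psi$ is decreasing in that range, so the path has length at least $d(1-23\psi(d))$.

If there is no rainbow $P_k$, this quantity is less than $k$. This gives $d=O(k)$, and then $d\le k+O(\sqrt k\log^{3/2}k)$. ∎

### Proof of Theorem 4

Take a subsystem of maximum average degree $d$. Its minimum degree is at least $d/3$, and we may assume $d\ge2$. Replace each triple by a directed triangle, and label each arc by the third vertex of its triple.

The resulting digraph is Eulerian, its out-degrees are the degrees of the subsystem, and linearity gives (P). A rainbow directed path yields a loose path of the same length. The labelled form of Theorem 3 therefore gives $d-28\sqrt d\log^{3/2}d<k$. So $d\le k+O(\sqrt k\log^{3/2}k)$, and the original system has at most $dn/3$ triples. ∎

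## 4. Trees

We now prove Theorem 2. Assume $\varepsilon<1$, and put $\gamma=\varepsilon/2$ and $\sigma=\gamma/50$. Fix $a>0$ so small that
$$\frac{1+\gamma}{1+\varepsilon}+\frac{6a}{\sigma}<1-a. \tag{9}$$
Let $k$ be large and put $\Delta=\sqrt k/\log k$. Implied constants in this section depend only on $\varepsilon$. The notation $o(1)$ refers to $k\to\infty$, uniformly over all graphs and trees considered.

By passing to a subgraph, we may assume that the host graph $G$ has average degree $d\ge(1+\varepsilon)k$ and minimum degree $\delta\ge d/2\ge k/2$. Let $\Omega$ be the disjoint union of its vertex set and its colour set. Let $\pi$ be the distribution on $V(G)$ proportional to degree, so that
$$\mathbb E_{v\sim\pi}\,\frac1{d(v)}=\frac1d. \tag{10}$$

### 4.1 Consistent random rainbow paths

**Lemma 6.** *For $0\le j\le2\sigma k$ there are distributions $\nu_j$ on rainbow paths $(v_0,\dots,v_j)$ of $G$ such that $\nu_0=\pi$ and the following hold for $j\ge1$.*

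1. *Deleting the first vertex of a $\nu_j$-random path gives a $\nu_{j-1}$-random path. So does deleting the last vertex.*
2. *In either case, conditional on the remaining path, the deleted vertex takes each value with probability at most $(1+\gamma)/d(v)\le2/\delta$. Here $v$ is its neighbour on the path.*

*In particular, each vertex of a $\nu_j$-random path has distribution $\pi$.*

*Proof.* Put $\kappa=(1-8/\delta)^{-1}$. For large $k$ we have $\kappa^{2\sigma k}\le e^{34\sigma}\le1+\gamma$. We construct $\nu_j$ by induction, with the bound $\kappa^{j-1}/d(v)$ in part 2. Let $\nu_1$ be the uniform distribution on oriented edges.

Given $\nu_j$, sample $P\sim\nu_{j-1}$. Let $p$ be the conditional distribution of $u$, given that a $\nu_j$-random path has the form $uP$. Let $q$ be that of $u'$, given that it has the form $Pu'$.

Call a pair $(u,u')$ from the supports of $p$ and $q$ *forbidden* if $uPu'$ is not a rainbow path. This happens only if $u=u'$ or the two new edges have the same colour. So each $u$ is forbidden with at most two vertices $u'$, and conversely.

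We claim that $p$ and $q$ have a coupling that vanishes on forbidden pairs and is everywhere at most $\kappa\, p(u)q(u')$. By the max-flow min-cut theorem, it suffices to show that for all sets $A,B$,
$$\kappa\sum_{\substack{(u,u')\in A\times B\\ \text{not forbidden}}}p(u)q(u')\ \ge\ p(A)+q(B)-1 .$$
If the right side is positive, we may assume by symmetry that $q(B)>1/2$. The left side is then at least
$$\kappa\, p(A)\big(q(B)-4/\delta\big)\ge p(A)q(B)\ge p(A)+q(B)-1 .$$
This proves the claim.

Sample $(u,u')$ from this coupling, and let $\nu_{j+1}$ be the distribution of $uPu'$. Both $uP$ and $Pu'$ have distribution $\nu_j$. The conditional probabilities in part 2 grow by a factor of at most $\kappa$. ∎

### 4.2 The cost of a rooted tree

For an increasing function $f:2^\Omega\to\{0,1\}$, define
$$\tau(f)=a+\int_a^{1-a}(1-\mathbb Ef)\,dx .$$
By (1) and integration by parts,
$$\int_a^{1-a}x\,I(f)\,dx\le\tau(f),\qquad\int_a^{1-a}y\,I(f)\,dx\le1-\tau(f). \tag{11}$$

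For a rooted tree $U$, let $h_{U,v}(\omega)$ be the indicator that $G$ has a rainbow copy of $U$, rooted at $v$, whose colours and other vertices all lie in $\omega$. Put
$$\operatorname{cost}(U)=\mathbb E_{v\sim\pi}\,\tau(h_{U,v}).$$
A single vertex has cost $a$. A tree with no rainbow copy in $G$ has cost $1-a$.

**Lemma 7.** *If $U$ is obtained by identifying the roots of $U_1$ and $U_2$, then*
$$\operatorname{cost}(U)\le\operatorname{cost}(U_1)+\operatorname{cost}(U_2)+3a .$$

*Proof.* Put $\tau_0(f)=\int_0^1(1-\mathbb Ef)\,dx$, so that $|\tau(f)-\tau_0(f)|\le a$. Let $N=|\Omega|$. Consider the pairs consisting of an ordering of $\Omega$ and one of its $N+1$ prefixes. Since $\int_0^1\binom Njx^jy^{N-j}dx=1/(N+1)$, the number $\tau_0(f)$ is the proportion of these pairs for which $f$ vanishes on the prefix.

Fix $v$, and take a pair whose prefix has $h_{U_1,v}=1$ and $h_{U,v}=0$. Write the ordering as $ABC$, where $AB$ is the chosen prefix and $A$ is the shortest prefix with $h_{U_1,v}(A)=1$. Then $h_{U_2,v}(B)=0$, since otherwise the two copies would combine to a rainbow copy of $U$.

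Map this pair to the ordering $BAC$ with prefix $B$. The map is injective, because $A$ is the shortest prefix of $AC$ on which $h_{U_1,v}=1$. Hence
$$\tau_0(h_{U,v})\le\tau_0(h_{U_1,v})+\tau_0(h_{U_2,v}).$$
Pass to $\tau$ and average over $v$. ∎

The next lemma is the analogue for trees of the argument in Section 3.

**Lemma 8.** *Let $S$ be a tree with at most $k$ edges and maximum degree at most $\Delta$. Suppose every vertex of $S$ is within distance $2\sigma k$ of a path $z_0\dots z_r$ in $S$, called the spine, where $r\ge0$. Let $U$ be a rooted tree. Form $U'$ by identifying the root of $U$ with $z_0$, and root $U'$ at $z_r$. Then*
$$\operatorname{cost}(U')\le\operatorname{cost}(U)+(1+\gamma)\frac{e(S)}d+o(1).$$

*Proof.* **Step 1: a tour of $S$.** In this proof, the *children* of a vertex of $S$ are its neighbours further from the spine. Put $s=(\log k)^{1/4}$. A child is *big* if its subtree has at least $s$ vertices, and *small* otherwise.

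We define a sequence of paths $R_0,\dots,R_N$ in $S$, where $N=2e(S)$. Start with $R_0=(z_0)$. On first reaching the path $(z_i)$, perform a depth-first search of the descendants of $z_i$, always visiting small children before big ones. During the search, the current path runs from $z_i$ to the current vertex. When the search ends, and if $i<r$, pass to $(z_i,z_{i+1})$ and then to $(z_{i+1})$.

Step $t$ takes $R_t$ to $R_{t+1}$. It either adds an end vertex (a *push*) or deletes one (a *pop*). The neighbour of that vertex on the path is the *pivot* of the step. Let $t^*\in\{t,t+1\}$ be the index of the shorter of the two paths. Each vertex of $S$ belongs to $R_t$ during a single interval of times.

Use Lemma 6 to define random rainbow embeddings $\phi_t$ of $R_t$, independent of $\omega$. Start with $\phi_0\sim\pi$. At a push, sample the new vertex from its conditional distribution given the current path. At a pop, restrict the embedding. Then $\phi_t\sim\nu_{e(R_t)}$ for every $t$.

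At step $t$, let $v_t$ be the image of the pivot. Let $B_t=\{c,u\}$, where $u$ is the image of the added or deleted vertex and $c=c(v_tu)$ is the colour of $v_tu$. We have $v_t\sim\pi$. Conditional on $\phi_{t^*}$, the vertex $u$ has a distribution $p_t$ on the neighbours of $v_t$, with
$$p_t(u)\le\frac{1+\gamma}{d(v_t)}\le\frac2\delta. \tag{12}$$

**Step 2: the cost of one step.** Let $F_t(\omega)$ be the indicator that $\phi_t$ extends to a rainbow embedding of $U\cup R_0\cup\dots\cup R_t$ whose additional vertices and colours all lie in $\omega$. This is an increasing function of $\omega$, determined by $\phi_t$. By definition,
$$F_{t+1}(\omega)=F_t(\omega\setminus B_t)\ \text{ at a push},\qquad F_{t+1}(\omega\cup B_t)\ge F_t(\omega)\ \text{ at a pop}.$$

Write $\langle Y\rangle=\int_a^{1-a}\mathbb EY\,dx$, where the expectation is over both $\omega$ and the embeddings. At a push, put
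$$J_t=\langle F_t(\omega)-F_t(\omega\setminus B_t)\rangle,\qquad\theta_t=\tau(F_t),\qquad Q_t=-\sum_up_t(u)\beta_{c(v_tu)}\beta_u .$$
At a pop, put
$$J_t=\langle F_{t+1}(\omega\cup B_t)-F_{t+1}(\omega)\rangle,\qquad\theta_t=1-\tau(F_{t+1}),\qquad Q_t=\sum_up_t(u)\alpha_{c(v_tu)}\alpha_u .$$
Here $\tau$ is computed with the embedding fixed, so $\theta_t\in[0,1]$ is a function of $\phi_{t^*}$.

In both cases $\langle\max(F_t-F_{t+1},0)\rangle\le J_t$. Since $F_0=h_{U,\phi_0(z_0)}$ and $F_N=h_{U',\phi_N(z_r)}$,
$$\operatorname{cost}(U')-\operatorname{cost}(U)=\langle F_0-F_N\rangle\le\sum_tJ_t. \tag{13}$$

Condition on $\phi_{t^*}$ and apply (3), (12) and (11). The neighbours of $v_t$ and the colours at $v_t$ are all distinct, so
$$J_t\le(1+\gamma)\,\mathbb E\frac{\theta_t}{d(v_t)}+K_t,\qquad\text{where }K_t=\langle F_{t^*}Q_t\rangle. \tag{14}$$

By (2), (12) and $|\alpha_u|,|\beta_u|\le1/a$, we have the crude bound
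$$|K_t|\le\frac{2}{a\delta}\Big\langle\sum_c\partial_cF_{t^*}\Big\rangle\le\frac2{a\delta}=O(1/k). \tag{15}$$
Hence $J_t=O(1/k)$, and so
$$\Lambda:=\sum_t\langle|F_t-F_{t+1}|\rangle\le2\sum_tJ_t+1=O(1). \tag{16}$$

**Step 3: the first-order terms.** Suppose a non-spine edge is pushed at step $t$ and popped at step $t'$. Then $\phi_{t'+1}=\phi_t$ and $v_{t'}=v_t$. Also $F_{t'+1}\le F_t$, because the tree to be embedded has grown. Hence $\theta_t+\theta_{t'}\le1$.

For $0<i<r$, pair the step $t$ that deletes $z_{i-1}$ with the step $t'$ that adds $z_{i+1}$. Again $v_t=v_{t'}$, and now
$$\theta_t+\theta_{t'}=1+\tau(F_{t'})-\tau(F_{t+1}).$$
The intervals $[t+1,t']$ for different $i$ are disjoint. So the quantities $\mathbb E|\tau(F_{t'})-\tau(F_{t+1})|$ sum to at most $\Lambda$.

There are at most $e(S)$ pairs in total, and at most two steps remain unpaired. By (10),
$$\sum_t\mathbb E\frac{\theta_t}{d(v_t)}\le\frac{e(S)}d+\frac{\Lambda+2}{\delta}=\frac{e(S)}d+o(1). \tag{17}$$

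It remains to show that $\sum_tK_t\le o(1)$. As in Section 3, we move to a nearby position from which the pivot is well spread.

**Step 4: most steps have such a position.** For $z\notin\{z_0,z_r\}$, let $t^-(z)$ be the last time before $z$ joins the current path. Let $t^+(z)$ be the first time after it has left. Put $w=2\Delta s+2$. Call step $t$ *good* if its pivot $z$ is not $z_0$ or $z_r$, and $|t^*-\hat t|\le w$ for some $\hat t\in\{t^-(z),t^+(z)\}$.

The subtrees of the small children of $z$ are searched first, in at most $2\Delta s$ steps. So for $z\notin\{z_0,z_r\}$ the following steps with pivot $z$ are good:

- the pushes and pops of its small children;
- the push of its first big child and the pop of its last big child;
- the steps along the spine.

If $z$ has $b_z$ big children, at most $2\max(b_z-1,0)$ steps with pivot $z$ remain. The sum $\sum_z\max(b_z-1,0)$ is at most the number of big vertices with no big child. These vertices have disjoint subtrees, so there are at most $k/s$ of them.

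At most $4\Delta$ steps have pivot $z_0$ or $z_r$. Thus only $o(k)$ steps are not good. By (15), they contribute $o(1)$ to $\sum_tK_t$.

**Step 5: the good steps.** For each good step fix $\hat t$ as above, and write
$$K_t=\langle(F_{t^*}-F_{\hat t})Q_t\rangle+\langle F_{\hat t}\,Q_t\rangle. \tag{18}$$

Given the embeddings, $Q_t$ is a sum of independent mean-zero terms. By (12), these terms have size $O(1/k)$ and total variance $O(1/k)$. By (4), $|Q_t|=O(\sqrt{\log k/k})$ outside an event of probability at most $2k^{-3}$. We always have $|Q_t|\le a^{-2}$.

Bound $|F_{t^*}-F_{\hat t}|$ by the sum of the increments $|F_j-F_{j+1}|$ between these two times. Each increment is used for $O(w)$ steps $t$. So the first terms in (18) sum to at most
$$O\big(w\Lambda\sqrt{\log k/k}\big)+O(k^{-2})=O\big((\log k)^{-1/4}\big)=o(1).$$

For the second term, condition on $\phi_{\hat t}$, which determines $F_{\hat t}$. By Lemma 6 and the definition of $t^\pm(z)$, the vertex $v_t$ now takes each value with probability at most $2/\delta$. The conditional average of $Q_t$ over the embeddings is $\sum m_{cu}\alpha_c\alpha_u$ or $-\sum m_{cu}\beta_c\beta_u$, where
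$$m_{cu}=\mathbb E\big[\,p_t(u)\,\mathbf 1\{v_tu\text{ is an edge of colour }c\}\ \big|\ \phi_{\hat t}\big].$$

At most one vertex is joined to $u$ in colour $c$, so $m_{cu}\le4/\delta^2$. At most one edge at $v_t$ has colour $c$, so $\sum_um_{cu}\le2/\delta$. Also $\sum_{c,u}m_{cu}=1$.

Apply Lemma 5 with $L=1$ and $\lambda=3\log k$. Integrating over $x\in[a,1-a]$ and using (1) gives
$$\langle F_{\hat t}\,Q_t\rangle\le O\big(k^{-3/2}\sqrt{\log k}\big).$$
There are at most $2k$ steps, so these terms also sum to at most $o(1)$.

Thus $\sum_tK_t\le o(1)$. Together with (13), (14) and (17), this proves the lemma. ∎

### 4.3 Proof of Theorem 2

Take $k$ so large that the error term in Lemma 8 is at most $a$. Let $U$ be a rooted tree with at most $k$ edges and maximum degree at most $\Delta$. Children and descendants now refer to the root of $U$.

Call a vertex *heavy* if it has at least $\sigma k$ proper descendants. Let $b(U)$ be the number of heavy vertices with no heavy child, or $1$ if there is no heavy vertex. The vertices counted have disjoint subtrees, so $b(U)\le1/\sigma$. We prove by induction on $b(U)$ that
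$$\operatorname{cost}(U)\le(1+\gamma)\frac{e(U)}d+\big(6b(U)-4\big)a. \tag{19}$$

Start at the root. As long as the current vertex has exactly one heavy child, move to that child. Let $z_0$ be the final vertex, and take the path from $z_0$ to the root as the spine. The subtree of any non-heavy child of a spine vertex lies within distance $\sigma k+1\le2\sigma k$ of the spine.

If $z_0$ has no heavy child, apply Lemma 8 with $S=U$, starting from a one-vertex tree. This gives $\operatorname{cost}(U)\le(1+\gamma)e(U)/d+2a$, which implies (19).

Otherwise $z_0$ has at least two heavy children. Split its subtree into two trees $U_1,U_2$, rooted at $z_0$ and sharing only $z_0$, each containing a heavy child of $z_0$. Then $b(U_1)+b(U_2)=b(U)$. Let $S$ be $U$ with the proper descendants of $z_0$ removed. Lemmas 7 and 8 give
$$\operatorname{cost}(U)\le\operatorname{cost}(U_1)+\operatorname{cost}(U_2)+(1+\gamma)\frac{e(S)}d+4a,$$
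and (19) follows by induction.

Finally, let $T$ be a tree as in Theorem 2, rooted arbitrarily. By (19) and (9),
$$\operatorname{cost}(T)\le\frac{1+\gamma}{1+\varepsilon}+\frac{6a}\sigma<1-a .$$
A tree with no rainbow copy has cost exactly $1-a$, so $G$ contains a rainbow copy of $T$. ∎
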